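\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Simple zeros and non-vanishing]{Simple zeros and non-vanishing \\ for Langlands $L$-functions over function fields}
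\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a split semisimple group over any global function field. Given finitely many non-trivial irreducible representations $r$ of the dual group, we construct infinitely many globally generic cuspidal representations $\pi$ such that all zeros of each $L(s,\pi,r)$ are simple and $L(1/2,\pi,r)\neq 0$. The field of constants is not extended. We also prove that the order of vanishing is minimal for a proportion tending to one of the cusp forms in certain congruence classes.
\end{abstract}

\maketitle

\section*{Introduction}

We study the zeros of the Langlands $L$-functions $L(s,\pi,r)$ of a split semisimple group $\G$ over a global function field $F$. The field of constants $\FF_q$ is arbitrary and stays fixed, and $r$ is any non-trivial irreducible representation of the dual group.

Lomel\'i \cite{Lo} proves the Ramanujan Conjecture for globally generic representations of the unitary groups, and the Riemann Hypothesis for their Langlands-Shahidi $L$-functions. For recent work on the Ramanujan Conjecture for other groups, see \cite{CH, GLR, OA}. For tempered $\pi$, the theorems of Deligne, L.~Lafforgue and V.~Lafforgue place the zeros of every $L(s,\pi,r)$ on the line $\Re(s)=1/2$. One then asks whether these zeros are simple, whether different $L$-functions have different zeros, and whether the central value can vanish when the root number does not force it to. Over number fields such questions belong to the Grand Simplicity Hypothesis \cite{RS} and to the minimalist conjecture. Over function fields they cannot be settled for all $\pi$ at once, since Ulmer found $L$-functions with zeros of arbitrarily high order \cite{Ul2}.

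Our main result, Theorem~\ref{main}, gives the expected answer to all three questions for infinitely many cusp forms on every $\G$. It starts from any cuspidal $\pi$ with Zariski dense Langlands parameter, finitely many $r$, and finitely many points. It produces infinitely many cuspidal $\pi'$ for which \emph{every} zero of each $L(s,\pi',r)$ is simple. Apart from zeros forced by a sign, these $L$-functions have no common zeros and do not vanish at the given points. Corollary~\ref{cor} is the unconditional statement of the abstract, and Theorem~\ref{density} is a density one statement.

The earlier general results known to us let the field of constants grow. This is so for the work of Katz and Sarnak \cite{KS}, for that of Chavdarov \cite{Cha} and Kowalski \cite{Ko} on simplicity and independence of zeros, and for Ulmer's non-vanishing theorem for twists \cite{Ul1}. With $q$ fixed, density one non-vanishing was recently proved for quadratic characters \cite{KPS, Chow}. Over number fields, analytic methods give non-vanishing of character twists up to degree four \cite{RY}. Here the degree is unrestricted, and $\G$ may be a group such as $E_8$, which has no characters to twist by.

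We do not prove that the zeros are linearly independent over $\QQ$. The density in Theorem~\ref{density} is taken within a congruence class, not among all cusp forms. We also assume that $\G$ is split, so the unitary groups themselves are not covered.

Let us describe the contents. In \S~\ref{sec:L} we recall Langlands parameters, and we construct a globally generic $\pi$ with Zariski dense parameter and root numbers $1$. In \S~\ref{sec:prime} we choose a large prime $\ell$ at which the parameter of $\pi$ is rigid. In \S~\ref{sec:twist} we obtain a substitute for character twists. For a set $Q$ of suitable places, and each character $\chi$ of $\ell$-power order of $\prod_{v\in Q}\mathbf{T}(k_v)$, there is a cuspidal $\pi_\chi$ congruent to $\pi$. This is the simplest case of the Taylor-Wiles method \cite{TW}, in the form given to it by B\"ockle, Harris, Khare and Thorne \cite{BHKT}.

In \S\S~\ref{sec:triple} and \ref{sec:var} we show that the zeros of $L(s,\pi_\chi,r)$ move freely with $\chi$. The first derivative of the zeros coming from $\pi$ is a triple cup product, which is governed by a Heisenberg extension of $F$. The main difficulty is that each $v\in Q$ brings in many new zeros. These coincide modulo $\ell$ whenever a weight is repeated, and adding further places to separate them brings in still more. We control a mixed second derivative of the new zeros, and we choose all places of $Q$ at once, at random and of the same degree. The zeros of each place are then separated by the other places. The main theorems are proved in \S~\ref{sec:main}.

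Several of the ideas have well known antecedents. Group ring elements that interpolate twisted $L$-values go back to Mazur and Tate \cite{MT}, and Kriz and Nordentoft use them for non-vanishing \cite{KN}. Auxiliary primes are used to lower Selmer ranks by Mazur and Rubin \cite{MR}, and nilpotent governing extensions in the style of R\'edei are central to Smith's work \cite{Sm}. Choosing several auxiliary primes together, to avoid controlling a prime by itself, appears in \cite{KLR}.

\section{Langlands parameters and \texorpdfstring{$L$}{L}-functions}\label{sec:L}

\subsection{Notation} Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\FF_q$, of characteristic $p$. A place $v$ has residue field $k_v$ of order $q_v$, decomposition group $D_v$, inertia group $I_v$ and geometric Frobenius $\Fr_v$. A bar over a curve denotes base change to $\overline{\FF}_q$, and $\Fr$ is the geometric Frobenius of $\FF_q$.

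Let $\G\neq 1$ be a split connected semisimple group, with Borel subgroup $\mathbf{B}=\mathbf{T}\mathbf{N}$. Let $\hG\supset\hT$ be the dual group over $\ZZ$. We fix $\Qbar\subset\mathbb{C}$ and take cuspidal representations to be defined over $\Qbar$. The letter $\lambda$ denotes a place of $\Qbar$ above a prime $\ell\neq p$.

\begin{theorem}\label{param}
Let $\pi$ be a cuspidal representation of $\G(\mathbb{A}_F)$, unramified outside a finite set $S$.
\begin{itemize}
\item[(i)] {\rm \cite{VLa, GL}.} There is a continuous semisimple $\sigma:\pi_1(X-S)\to\hG(\Qbar_\lambda)$ matching the Satake parameters of $\pi$. If $\pi_v$ is a subquotient of the normalized principal series of a character $\xi$, then the semisimplification of $\sigma$ at $v$ is the $\hT$-valued parameter of $\xi$.
\item[(ii)] {\rm \cite{Chin}, \cite[\S~6]{BHKT}.} If $\sigma$ has Zariski dense image for one $\lambda$, then it does for all $\lambda$, and it is determined up to conjugacy by almost all Satake parameters. We then say that $\pi$ has \emph{full monodromy}.
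\item[(iii)] {\rm \cite{Lar}, \cite[\S~6]{BHKT}.} Suppose that $\pi$ has full monodromy. There is a number field $E$ such that, for all $\ell$ split in $E$ outside a set of density zero, a conjugate of $\sigma$ has image contained in $\hG(\ZZ_\ell)$ and containing the image of $\hG^{\rm sc}(\ZZ_\ell)$.
\end{itemize}
\end{theorem}

Part (i) also holds for Levi subgroups, with the Weil group in place of $\pi_1$.

\subsection{\texorpdfstring{$L$}{L}-functions}\label{weil} Suppose that $\pi$ has full monodromy. Take $S$ non-empty and let $j:U=X-S\to X$ be the inclusion. Let $r$ be a non-trivial irreducible representation of $\hG$. The geometric monodromy group of $\sigma$ is normal in $\hG$ with abelian quotient, so it equals $\hG$. Hence $\mathcal{V}=r\circ\sigma$ is geometrically irreducible, and it is pure of weight $0$ by \cite{LLa}. The partial and the complete $L$-functions are
\[
L^S(s,\pi,r)=\det\bigl(1-q^{-s}\Fr\mid H^1_c(\overline U,\mathcal V)\bigr),\quad
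L(s,\pi,r)=\det\bigl(1-q^{-s}\Fr\mid H^1(\overline X,j_*\mathcal V)\bigr).
\]
We call the eigenvalues of $\Fr$ their \emph{inverse roots}. By \cite{De}, the inverse roots of $L(s,\pi,r)$ are algebraic of absolute value $\sqrt q$, and $\alpha\mapsto q/\alpha$ carries them to those of $L(s,\pi,r^\vee)$. The quotient
\begin{equation}\label{euler}
L^S(s,\pi,r)/L(s,\pi,r)=\prod_{w\in S}\det\bigl(1-q_w^{-s}\Fr_w\mid \mathcal V^{I_w}\bigr)
\end{equation}
has inverse roots of absolute value at most $1$. Thus $L(s,\pi,r)$ is determined by the Satake parameters, and it does not depend on $\lambda$.

We say that a zero of $L(s,\pi,r)$ is \emph{forced} if $r$ is symplectic, $q^s=\pm\sqrt q$, and the order of the zero is odd. There is a forced zero at $s=1/2$ exactly when $r$ is symplectic and $\varepsilon(1/2,\pi,r)=-1$.

\subsection{Existence of representations with full monodromy}

\begin{proposition}\label{exist}
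There is a globally generic cuspidal $\pi$ with full monodromy such that $\varepsilon(1/2,\pi,r)=1$ for every symplectic $r$.
\end{proposition}

\begin{proof}
Fix a non-degenerate character $\psi$ of $\mathbf N(F)\backslash\mathbf N(\mathbb A_F)$ and three places $v_1,v_2,v_3$. Let $u$ be a variable place of large degree. Choose a character $\chi_u$ of $\mathbf T(k_u)$ that is trivial on the $2$-torsion and on the center $Z_\G(\FF_q)$, and whose composites with the coroots are distinct and non-trivial.

Take a non-zero $f=\otimes f_w$ in the compact induction of $\psi$ to $\G(\mathbb A_F)$, as follows. At $v_1$ and $v_2$ it is Iwahori invariant and not orthogonal to the Steinberg representation, which occurs discretely in $L^2(\mathbf N(F_w)\backslash \G(F_w),\psi_w)$. At $u$ it is supported on $\mathbf N(F_u)\,{\rm Iw}_u$ and transforms by $\chi_u$ under the Iwahori subgroup ${\rm Iw}_u$. Elsewhere it is spherical and independent of $u$. The Poincar\'e series $P_f(g)=\sum_{\gamma\in\mathbf N(F)\backslash\G(F)}f(\gamma g)$ has compact support modulo $\G(F)$.

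Let $z$ lie in the tensor product of the centers of the Iwahori-Hecke algebras at $v_1,v_2$ and the spherical Hecke algebra at $v_3$. We unfold $\langle zP_f,P_f\rangle$. Since $\mathbf N(F)\backslash\mathbf N(\mathbb A_F)$ is compact, each $\mathbf N(F)$-double coset that contributes has a representative lying in ${\rm Iw}_u$ and in a finite set independent of $u$. For $\deg u$ large, this representative lies in $\mathbf B(F)$. As $\psi$ is non-degenerate, only the central elements then contribute. Hence
\[
\langle zP_f,P_f\rangle/\|P_f\|^2=\langle zf,f\rangle/\|f\|^2\quad\text{for $\deg u$ large.}
\]
So the spectral measure of $P_f$ tends weakly to that of $f_{v_1}\otimes f_{v_2}\otimes f_{v_3}$. The latter is tempered, because $\mathbf N(F_w)$ is amenable. Therefore, for $\deg u$ large, $P_f$ has positive spectral mass on representations $\pi$ whose cuspidal supports at $v_1,v_2$ are as close as we like to that of the Steinberg representation, and whose Satake parameter at $v_3$ is as close as we like to a unitary one.

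Such a $\pi$ is a subquotient of a representation induced from a cuspidal representation of a Levi subgroup \cite{MW}. So it has a parameter $\sigma$ with values in the dual Levi subgroup. Each irreducible constituent of $\Ad\circ\,\sigma$ is pure of some real weight \cite{LLa}, and the place $v_3$ shows that this weight is close to $0$. By \cite[1.8.4]{De}, the Frobenius weights at $v_i$ differ from these weights by the eigenvalues of the neutral element of an $\mathfrak{sl}_2$-triple through the local monodromy. Those eigenvalues are integers. It follows that the monodromy at $v_1$ and $v_2$ is regular nilpotent. The Levi subgroup is therefore $\G$. Hence some such $\pi$ is cuspidal and not orthogonal to $P_f$, and so it is globally generic.

After conjugation, $\sigma(I_u)$ is a subgroup of $\hT$ on which the roots are distinct non-trivial characters. It normalizes the reductive Lie algebra $\mathfrak l$ of the Zariski closure of the image of $\sigma$. So $\mathfrak l$ is a sum of root spaces and a subspace of ${\rm Lie}\,\hT$. A proper reductive subalgebra of maximal rank is centralized by a non-central semisimple element, and a regular nilpotent element is not. Thus $\mathfrak l$ contains all root spaces, and $\pi$ has full monodromy.

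Finally, let $r$ be symplectic. At $v_1$ and $v_2$ the parameter is a central twist of the Steinberg parameter and is close to it, hence equal to it. These two places contribute the same sign to the root number. At $u$ the local root number is a product of values of $\chi_u$ on elements of order at most $2$, so it is $1$. At the other places it is $1$.
\end{proof}

\section{The auxiliary prime}\label{sec:prime}

\subsection{Data and constants} From now on we fix a cuspidal $\pi$ with full monodromy. We fix $S$ as in \S~\ref{weil}, and a level $\cK=\prod\cK_w\subset\prod\G(\mathcal O_w)$, maximal outside $S$, with $\pi^{\cK}\neq0$. We also fix:
\begin{itemize}
\item a non-empty finite set $\cR$ of non-trivial irreducible representations of $\hG$, stable under duality;
\item a finite set $A$ of algebraic numbers of absolute value $\sqrt q$, stable under $\alpha\mapsto q/\alpha$, which contains $\pm\sqrt q$ and the inverse roots of $L(s,\pi,r)$ for $r\in\cR$.
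\end{itemize}
Let $B$ be the union of $A$ and the numbers $b$ and $q/b$, where $b$ is an inverse root of some $L^S(s,\pi,r)$, $r\in\cR$. Let $\Omega$ consist of the roots of $\hG$ and the non-zero weights of the members of $\cR$.

A quantity is \emph{bounded} if it has a bound in terms of these data alone. We choose, in this order, a large bounded integer $k$, a large power $M$ of $2$, and a large prime $\ell$. The sizes of $k$ and $M$ are specified in \S~\ref{sec:main}.

Let $e$ be the order of the kernel of $\hG^{\rm sc}\to\hG$. Choose a non-zero $\Qbar$-valued form $f\in\pi^{\cK}$. Let $\mathcal W$ be a functional on cusp forms with $\mathcal W(f)\neq0$: a Whittaker coefficient at some point if $\pi$ is globally generic, and evaluation at some point otherwise. We enlarge the field $E$ of Theorem~\ref{param} so that it is Galois over $\QQ$ and contains $B$, the values of $f$, and the roots of unity of order $pe$.

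\begin{lemma}\label{kummer}
If $M$ is large, there are infinitely many $\ell$ as in Theorem~\ref{param}(iii), with $\ell\equiv 1 \bmod eM$, and a place $\lambda\mid\ell$ such that
\[
\alpha^d\equiv-1 \bmod\lambda\quad\text{for all }\alpha\in A,\qquad\text{where } d=(\ell-1)/M .
\]
\end{lemma}

\begin{proof}
Let $E_\infty$ be generated over $E$ by all $2$-power roots of $1$ and of the numbers $\alpha/\sqrt q$. These numbers have absolute value $1$, so $\sqrt q$ is multiplicatively independent of them. By Kummer theory \cite{Ri}, the $2$-power roots of $q$ generate an infinite extension of $E_\infty$. So for $M$ large, $y=q^{1/2M}$ does not lie in $E_\infty(y^2)$.

By the \v Cebotar\"ev theorem, a positive density of $\ell$ have a place $\lambda$ of degree one in $E(\mu_{eM},(\alpha/\sqrt q)^{1/M},y^2)$ at which $y^2$ is not a square. At such a place, $(\alpha/\sqrt q)^d\equiv1$ and $(\sqrt q)^d=y^{\ell-1}\equiv-1$.
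\end{proof}

\subsection{Reduction modulo \texorpdfstring{$\ell$}{l}} Fix such a $\lambda$ and write $\FF=\FF_\ell$. Let $\bar\sigma:\pi_1(U)\to\hG(\FF)$ be the reduction of $\sigma$. Let $\hg$ be the Lie algebra of $\hG$ over $\FF$, and let $V_r$ be the reduction of $r$. We regard both as sheaves on $U$. We use the same letters for elements of $B$ and for their reductions.

For a place $w$, put $\partial^i_w(V)=\bigoplus_{x\mid w}H^i(I_x,V)$, the sum being over the geometric points above $w$. For an $\FF[\Fr]$-module $N$, the cohomology $H^*(F_w,V\otimes N)$ vanishes if $\Fr$ has no eigenvalue $1$ on $\partial_w^*(V)\otimes N$. When the cohomology of a module at $w$ vanishes, we call the module \emph{acyclic at $w$}.

\begin{lemma}\label{large}
If $\ell$ is large, the following hold.
\begin{itemize}
\item[(a)] The $V_r$, $r\in\cR$, are non-trivial, absolutely irreducible and pairwise non-isomorphic $\pi_1(\overline U)$-modules. The same holds for the simple factors of $\hg\cong\hg^\vee$. Moreover $\hg$ acts non-trivially on $V_r$, and $H^1(\bar\sigma(\pi_1(\overline U)),V_r)=0$.
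\item[(b)] The elements of $B$ are units, and they are distinct modulo $\lambda$.
\item[(c)] $H^1(U,\hg)=0$.
\item[(d)] The eigenvalues of $\Fr$ on $H^1_c(\overline U,V_r)$ and $H^1(\overline U,V_r)$ lie in $B$. Those on $\partial^*_w(V_r)$, $w\in S$, lie in $B-A$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\hG^{\rm sc}(\FF)$ is perfect, so its image lies in $\bar\sigma(\pi_1(\overline U))$. The highest weights are small compared with $\ell$, which gives the first assertions of (a). The last one follows from \cite[Theorem~E]{No}: a subgroup of ${\rm GL}_n(\FF_\ell)$ acting semisimply on $\FF_\ell^n$ has trivial $H^1$ there, when $\ell$ is large compared with $n$. Part (b) is clear.

By (a), the compactly supported cohomology of $V_r$ and of $\hg$ on $\overline U$ lies in degree $1$. Its characteristic polynomial is the reduction of the partial $L$-function. The non-zero algebraic number $L^S(1,\pi,\Ad)$ is a unit at $\lambda$ for $\ell$ large. So $H^*_c(U,\hg^\vee(1))=0$, and duality gives (c).

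The first assertion of (d) follows in the same way. The exact sequence
\begin{equation}\label{boundary}
0\to\bigoplus_{w\in S}\partial^0_w(V_r)\to H^1_c(\overline U,V_r)\to H^1(\overline U,V_r)\to\bigoplus_{w\in S}\partial^1_w(V_r)\to0
\end{equation}
then shows that the eigenvalues on $\partial^*_w(V_r)$ lie in $B$.

Suppose that $\alpha\in A$ is an eigenvalue on $\partial_w^0(V_r)$, and put $n=\deg w$. Then $\alpha^{2n}$ is an eigenvalue of $\Fr_w$ on $(V_r\otimes V_r)^{I_w}$. It is therefore an eigenvalue on $V_{r'}^{I_w}$ for some irreducible summand $r'$ of $r\otimes r$. Applying \eqref{boundary} to $r'$ if $r'$ is non-trivial, we get $\alpha^{2n}\equiv b^n$, where $b$ is $1$ or an inverse root of $L^S(s,\pi,r')$. Since $|\alpha^2|=q>|b|$, this is impossible for $\ell$ large. The case of $\partial^1_w$ follows by duality.
\end{proof}

\subsection{Admissible places}\label{adm} We call a place $v\notin S$ \emph{admissible} if it satisfies two conditions. Its degree is an odd multiple of $d$. And $\bar\sigma(\Fr_v)$ is conjugate in $\hG(\FF)$ to an element $t_v\in\hT(\FF)$ for which the values $\mu(t_v)$, $\mu\in\Omega$, are distinct and different from $\pm1$.

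For admissible $v$ we have $q_v\equiv1 \bmod \ell$, and $t_v$ is regular with trivial stabilizer in the Weyl group. Since $\alpha^{\deg v}\equiv-1$ for $\alpha\in A$, no element of $A$ is an eigenvalue of $\Fr$ on $\partial^*_v(V_r)$.

We now choose $t_1,\dots,t_k$ in the image of the $M$-torsion of $\hT^{\rm sc}(\FF)$ such that
\begin{equation}\label{ti}
\text{the $\mu(t_i)$, for $\mu\in\Omega$ and $1\le i\le k$, are distinct and not in $\{1\}\cup\{b^d: b\in B\}$.}
\end{equation}
This is possible for $M$ large, because there are boundedly many conditions and each excludes a proportion $O(1/M)$ of the choices. Since $\mu(t_i)^M=1$, each $\mu(t_i)$ has $d$ distinct $d$-th roots in $\FF$.

For an odd multiple $n$ of $d$, let $\mathcal P_i(n)$ be the set of places of $U$ of degree $n$ at which $\bar\sigma(\Fr_v)$ is conjugate to $t_i$. These places are admissible. The cyclic group $\bar\sigma(\pi_1(U))/\bar\sigma(\pi_1(\overline U))$ has order dividing $e$, and $e$ divides $n$. So $t_i$ is the image of an element of $\pi_1(U)$ of degree $n$.

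\section{Twists of a cuspidal representation}\label{sec:twist}

\subsection{Deformations} Let $Q$ be a finite set of admissible places, and put $U_Q=U-Q$. Let $\Delta_v$ be the maximal quotient of $\mathbf T(k_v)$ of $\ell$-power order, and put $\Delta_Q=\prod_{v\in Q}\Delta_v$. Since $H^0(U,\hg)=0$, the deformations of $\bar\sigma$ to $\pi_1(U_Q)$ are represented by a complete local $\ZZ_\ell$-algebra $R_Q$ \cite[\S~5]{BHKT}. Its reduced tangent space is $H^1(U_Q,\hg)$. By Lemma~\ref{large}(c) and the existence of $\sigma$, we have $R_\emptyset=\ZZ_\ell$.

On $D_v$, $v\in Q$, every deformation is conjugate to a unique $\hT$-valued homomorphism that reduces to the unramified one given by $t_v$. Indeed, a Frobenius lift can be conjugated into $\hT$, because $t_v$ is regular. The tame relation and the congruence $q_v\equiv1$ then force inertia into $\hT$, by induction on the length of the ring.

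By class field theory, the restrictions to inertia make $R_Q$ a $\ZZ_\ell[\Delta_Q]$-algebra. Its quotient by the augmentation ideal is $R_\emptyset=\ZZ_\ell$. By Nakayama's lemma,
\begin{equation}\label{surj}
\ZZ_\ell[\Delta_Q]\longrightarrow R_Q\quad\text{is surjective.}
\end{equation}

\subsection{Automorphy} Let $\cK_0(Q)\subset\cK$ be the subgroup that is Iwahori at the places of $Q$. Let $\cK_1(Q)$ be the kernel of $\cK_0(Q)\to\Delta_Q$. Let $\mathcal A$ be the finite free $\ZZ_\ell$-module of $\ZZ_\ell$-valued cusp forms of level $\cK_1(Q)$. We use the following results of \cite[\S\S~11, 13]{VLa}, \cite{GL} and \cite[\S~8]{BHKT}.

The module $\mathcal A$ carries a commutative algebra of excursion operators, which commute with all Hecke operators. Each $\Qbar_\lambda$-valued character of this algebra gives a parameter, which satisfies Theorem~\ref{param}(i) for the cuspidal representations in its generalized eigenspace. A maximal ideal $\mathfrak n$ corresponds to the semisimplified reduction of these parameters. Call this reduction \emph{strongly irreducible} if no homomorphism with the same values on all invariant functions on $\hG$ lies in a proper parabolic subgroup. If it is strongly irreducible, and $\ell\nmid|\G(k_w)|$ for some place $w$, then $\mathcal A_{\mathfrak n}$ is free over $\ZZ_\ell[\Delta_Q]$.

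\begin{theorem}\label{twists}
For $\ell$ large, the map \eqref{surj} is an isomorphism. For each character $\chi$ of $\Delta_Q$, the corresponding deformation $\sigma_\chi$ is the parameter of a cuspidal representation $\pi_\chi$ of level $\cK_1(Q)$. Each $\pi_\chi$ has full monodromy, and it can be taken globally generic if $\pi$ is.
\end{theorem}

\begin{proof}
A proper parabolic subgroup has a trivial composition factor in $\hg$, and $\bar\sigma$ has none. By the Brauer-Nesbitt theorem, $\bar\sigma$ is strongly irreducible. Let $\mathfrak n$ be its maximal ideal. For $\ell$ large, $f$ lies in $\mathcal A$ and $\mathcal W(f)$ is a unit. Also $\mathcal W(\mathcal A)\subset\ZZ_\ell$, because $\mathcal W$ has only powers of $p$ as denominators. By Theorem~\ref{param}(ii), $f\in\mathcal A_{\mathfrak n}$.

Consider the double coset operators $U_t$, for $v\in Q$ and dominant $t\in\mathbf T(F_v)$. They commute, and they include the action of $\Delta_Q$. Decompose $\mathcal A_{\mathfrak n}$ according to the maximal ideals of the algebra they generate. Choose a summand $\mathcal A'$ in which the component $f'$ of $f$ has $\mathcal W(f')$ a unit. The eigenvalues of the $U_t$ on $\mathcal A'$ are congruent to $\delta_{\mathbf B}^{-1/2}\xi_v(t)$, where $\xi_v$ is an unramified character representing the Satake parameter of $\pi_v$. Replacing $t_v$ by a Weyl conjugate only relabels the characters $\chi$. So we may assume that $\xi_v$ reduces to $t_v$.

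The module $\mathcal A'$ is free over the local ring $\ZZ_\ell[\Delta_Q]$, and $f'$ is $\Delta_Q$-invariant. Thus $f'=\sum_\delta\delta f''$ for some $f''\in\mathcal A'$. The form $f_\chi=\sum_\delta\chi(\delta)^{-1}\delta f''$ transforms by $\chi$ and is congruent to $f'$, so $\mathcal W(f_\chi)\neq0$. Decompose $f_\chi$ according to excursion characters and irreducible cuspidal representations. Let $\pi_\chi$ be a constituent in which the component of $f_\chi$ is not killed by $\mathcal W$. Its parameter $\sigma'$ is a deformation of $\bar\sigma$.

In $\pi_\chi$ there is an eigenvector for the $U_t$ with eigenvalues $\delta_{\mathbf B}^{-1/2}\xi'_v(t)$, where $\xi'_v\equiv\xi_v$ and $\xi'_v$ restricts to $\chi_v$ on $\mathbf T(\mathcal O_v)$. By Casselman's lemma \cite[\S~4.1]{Ca}, $\xi_v'$ occurs in the normalized Jacquet module of $\pi_{\chi,v}$. By Theorem~\ref{param}(i), the $\hT$-valued form of $\sigma'|_{D_v}$ is Weyl conjugate to the parameter of $\xi'_v$. Both reduce to $t_v$, so they are equal. Therefore every character of $\ZZ_\ell[\Delta_Q]$ factors through $R_Q$, and \eqref{surj} is injective.

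The Lie algebra of the Zariski closure of the image of $\sigma_\chi$ is stable under $\sigma_\chi$. By Lemma~\ref{large}(a), it is a sum of simple factors. If a factor were missing, $\sigma_\chi$ would act on it through a finite linear group of bounded degree in characteristic zero. This group would have a simple subquotient of Lie type in characteristic $\ell$. For $\ell$ large this contradicts Jordan's theorem.
\end{proof}

Distinct $\chi$ give non-conjugate $\sigma_\chi$, as one sees on the groups $D_v$. So the $\pi_\chi$ represent, once each, the near equivalence classes of cuspidal representations that are unramified outside $S\cup Q$ and whose parameter reduces to $\bar\sigma$.

\subsection{Counting characters} We write $\fm$ for the maximal ideal of any of the rings $\FF[\Delta_Q]$.

\begin{lemma}\label{count}
Let $\theta\in\ZZ_\ell[\Delta_Q]$ and $Q'\subset Q$. Suppose that the image of $\theta$ in $\FF[\Delta_{Q'}]$ is not in $\fm^{D+1}$, and that $\ell^j\mid q_v-1$ for all $v\in Q'$. Then $\chi(\theta)=0$ for a proportion at most $D/\ell^j$ of the characters $\chi$ of $\Delta_Q$.
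\end{lemma}

\begin{proof}
The number of such $\chi$ is the $\ZZ_\ell$-rank of $\ZZ_\ell[\Delta_Q]/\theta$. This is at most $\dim\FF[\Delta_Q]/\theta$. By Nakayama's lemma over $\FF[\Delta_{Q-Q'}]$, the latter is at most $|\Delta_{Q-Q'}|\dim\FF[\Delta_{Q'}]/\theta$.

Write $\FF[\Delta_{Q'}]=\FF[x_1,x_2,\dots]/(x_i^{n_i})$, with all $n_i\geq\ell^j$. Let $x^a$ be the least monomial of $\theta$ in the degree lexicographic order, so that $\sum a_i\le D$. The elements $x^b\theta$ with $b_i<n_i-a_i$ have distinct least monomials. Hence
\[
\dim\FF[\Delta_{Q'}]/\theta\le\prod n_i-\prod(n_i-a_i)\le|\Delta_{Q'}|\,D/\ell^j.\qedhere
\]
\end{proof}

\section{Triple products}\label{sec:triple}

In this section, $S'$ is either $S$, or $S\cup\{v\}$ with $v$ admissible of degree $d$. Put $\Gamma=\pi_1(X-S')$. Let $\overline\Gamma$ be its geometric subgroup, and let $\Gamma_0$ be the kernel of $\bar\sigma$ in $\overline\Gamma$. We identify the cohomology of an affine curve with that of its fundamental group.

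\begin{lemma}\label{indep}
For each $r\in\cR$, let $h_{r,1},h_{r,2},\dots$ be linearly independent classes in $H^1(\overline\Gamma,V_r)$. Then $(h_{r,i}):\Gamma_0\to\bigoplus_{r,i}V_r$ is surjective.
\end{lemma}

\begin{proof}
By Lemma~\ref{large}(a), the restrictions to $\Gamma_0$ are linearly independent equivariant homomorphisms. The image is a submodule of a semisimple module. If it were proper, it would be killed by a non-zero map to some $V_r$. By Schur's lemma, this map would be a linear relation among the $h_{r,i}$.
\end{proof}

Let $W=\bigoplus_{r\in\cR}V_r\otimes N_r$, where the $N_r$ are $\FF[\Fr^{\pm1}]$-modules of bounded dimension. Put $W'=W^\vee(1)$, and define
\[
\Phi:W\otimes W'\to\hg^\vee(1),\qquad\Phi(w,w')(Y)=\langle Yw,w'\rangle .
\]
Let $a$ and $b$ be $1$-cocycles of $\Gamma$ with values in $W$ and $W'$. We call the pair $(a,b)$ \emph{non-degenerate} if
\begin{equation}\label{nondeg}
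\Phi(a(\gamma_1),b(\gamma_2))\neq\Phi(a(\gamma_2),b(\gamma_1))\quad\text{for some }\gamma_1,\gamma_2\in\Gamma_0 .
\end{equation}

Let $P$ be a finite set of places outside $S'$, and put $U'=X-S'-P$. Suppose that $W$, and hence $W'$, is acyclic at $S\cup P$. For $J\subset S'\cup P$, write $H^*_{c,J}$ for cohomology with compact support at the places of $J$. The class of $b$ lifts uniquely to $H^1_{c,S\cup P}(U',W')$. So $\Phi(a\cup b)$ is a class in $H^2_{c,S\cup P}(U',\hg^\vee(1))$. By Poincar\'e duality, this class is the same thing as a linear form
\[
x\longmapsto\langle x,a,b\rangle\quad\text{on}\quad H^1_{c,S'-S}(U',\hg).
\]

\begin{proposition}\label{random}
Let $(a,b)$ be non-degenerate, let $n$ be an odd multiple of $d$, and let $I\subset\{1,\dots,k\}$. Assume that the sets $\mathcal P_i(n)$, $i\in I$, do not meet $S'$. Assume that $W$ is acyclic at $S$ and at the places of these sets. Choose $v_i\in\mathcal P_i(n)$ uniformly and independently, and put $P=\{v_i:i\in I\}$.

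Then, for $\ell$ large, the form $\langle\,\cdot\,,a,b\rangle$ is zero with probability at most $\ell^{C_0}(2/\ell)^{|I|}$. Here $C_0$ is bounded and independent of $k$.
\end{proposition}

\begin{proof}
Let $\mathcal N=W\times W'\times\hg^\vee(1)$ be the Heisenberg group with law
\[
(w_1,w_1',y_1)(w_2,w_2',y_2)=\bigl(w_1+w_2,\,w'_1+w'_2,\,y_1+y_2-\Phi(w_1,w'_2)\bigr).
\]
A $1$-cochain $c$ satisfies $dc=\Phi(a\cup b)$ exactly when $(a,b,c)$ is a cocycle with values in $\mathcal N$.

\emph{Step 1.} Suppose that the form is zero. For $w\in P$, write $b|_{D_w}=d\beta_w$ with $\beta_w\in W'$. The class $\Phi(a\cup b)$ vanishes in $H^2_{c,S\cup P}$. So there is a cochain $c$ on $\pi_1(U')$ with $dc=\Phi(a\cup b)$, such that $c+\Phi(a\cup\beta_w)$ is a coboundary on $D_w$ for each $w\in P$. Since $a|_{D_w}$ is also a coboundary, this says that $(a,b,c)$ is a coboundary on $D_w$. We then say that $w$ \emph{splits} $c$. In particular, $(a,b,c)$ is unramified at $P$, so $c$ is a cochain on $\Gamma$.

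The cochains $c$ on $\Gamma$ with $dc=\Phi(a\cup b)$ form a set that does not depend on $P$. It is empty or a torsor under the cocycles of $\Gamma$ in $\hg^\vee(1)$. These form a space of dimension at most
\[
C_0=2\dim\hg+\dim H^1(\overline U,\hg^\vee),
\]
which is bounded. It remains to show that a given $c$ is split by a proportion at most $2/\ell$ of $\mathcal P_i(n)$.

\emph{Step 2.} Let $\Gamma_1$ be the image of $\Gamma$ in $\hG(\FF)\times\prod{\rm GL}(N_r)\times\FF^\times$, where the last factor records the cyclotomic character. The cocycle $(a,b,c)$ defines a homomorphism $\rho:\Gamma\to\mathcal N\rtimes\Gamma_1$. Call an element of $\mathcal N\rtimes\Gamma_1$ split if it is $\mathcal N$-conjugate to an element of $\Gamma_1$. This property is invariant under conjugation, and $w$ splits $c$ exactly when $\rho(\Fr_w)$ is split.

Let $\mathcal C=\rho(\overline\Gamma)\cap\hg^\vee(1)$. By \eqref{nondeg}, it contains a non-trivial commutator. It is a $\overline\Gamma$-submodule, so it contains a simple factor of $\hg^\vee$.

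Let $\gamma\in\Gamma$ have degree $n$, with $\bar\sigma(\gamma)$ conjugate to $t_i$. Then $\gamma$ fixes no non-zero vector of $W$ or $W'$. So if $y\in\mathcal C$ and both $\rho(\gamma)$ and $y\rho(\gamma)$ are split, then $y\in(\gamma-1)\hg^\vee(1)$. Since $q^n\equiv1$, every simple factor of $\hg^\vee(1)$ has non-zero coinvariants under $\gamma$. Hence at most a proportion $1/\ell$ of the coset $\mathcal C\rho(\gamma)$ is split.

\emph{Step 3.} The cover of $\overline X$ defined by $\rho$ has degree $\ell^{O(1)}$, and it is ramified at $O(\ell)$ points. Wild inertia acts through $\bar\sigma$. Its breaks are therefore bounded by the Swan conductor of $\sigma$ in a fixed faithful representation, which is bounded by the Grothendieck-Ogg-Shafarevich formula. So the cover has genus $\ell^{O(1)}$.

By Weil's theorem, the Frobenius classes of the places of degree $n$ are equidistributed in the corresponding coset of $\rho(\overline\Gamma)$, with relative error $\ell^{O(1)}q^{-n/2}$. As $n\ge(\ell-1)/M$, this error tends to zero as $\ell\to\infty$. So $\mathcal P_i(n)$ is non-empty, and Step~2 gives the required bound.
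\end{proof}

\section{Variation of the zeros}\label{sec:var}

Let $R$ be a quotient of $R_Q=\ZZ_\ell[\Delta_Q]$, and let $V_{r,R}$ be the composite of $r$ with the universal deformation. Modulo the maximal ideal, the perfect complex $R\Gamma_c(\overline U_Q,V_{r,R})$ has cohomology only in degree $1$. So $H^1_c(\overline U_Q,V_{r,R})$ is free over $R$, and it commutes with change of $R$. At the character $\chi$ it computes $L^{S\cup Q}(s,\pi_\chi,r)$.

By Hensel's lemma, each subset of $\FF$ cuts out a free direct summand, on which the residual eigenvalues of $\Fr$ lie in that subset. We study first the summand cut out by $A$, and then the summands created by $Q$.

\subsection{The old zeros}\label{old} Let $H_{r,R}$ be the summand cut out by $A$, and put $H_r=H_{r,\FF}$. By \S~\ref{adm}, the places of $Q$ contribute nothing to it. So $H_{r,R}$ is compatible with the maps $R_Q\to R_{Q'}$ for $Q'\subset Q$.

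By Lemma~\ref{large}(d) and \eqref{boundary}, $H_r$ is also the summand of $H^1(\overline U_Q,V_r)$ cut out by $A$. Hence the cup product $H_{r,R}\times H_{r^\vee,R}\to R$ is perfect. It is preserved by $\Theta=q^{-1/2}\Fr$. It is symmetric if $r$ is symplectic, and alternating if $r$ is orthogonal.

Let $\cR_0$ be a set of representatives of $\cR$ modulo duality. Let $\mathcal G\subset\prod_{r\in\cR}{\rm GL}(H_r)$ be the group preserving the pairings. It is a product, indexed by $\cR_0$, of general linear, orthogonal and symplectic groups. Let $\mathfrak h$ be its Lie algebra. Since $\mathcal G$ is smooth, we may trivialize the modules and their pairings over $\FF[\Delta_Q]$. Then $\Theta$ becomes a point of $\mathcal G(\FF[\Delta_Q])$, lifting a point $\Theta_0\in\mathcal G(\FF)$.

For an orthogonal transformation, the parities of the multiplicities of the eigenvalues $\pm1$ are determined by the rank and the determinant. The determinant of $\Theta$ on an orthogonal $H_{r,R_Q}$ is $\pm1$, because $R_Q$ is local and $\ell$ is odd. Therefore \emph{all $\pi_\chi$ have the same forced zeros as $\pi$}.

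Let $P_0(Z)$ be the product of the factors $Z\mp1$, one for each $r\in\cR$ and each forced inverse root $\pm\sqrt q$. For an endomorphism $g$ of $\bigoplus_{r\in\cR}H_{r,R}$, let $P_g$ be the Euclidean quotient of $\det(Z-g)$ by $P_0$. Put
\[
\varphi(g)=\disc(P_g)\prod_{\alpha\in A}P_g(\alpha/\sqrt q),\qquad\theta_Q=\varphi(\Theta)\in\ZZ_\ell[\Delta_Q].
\]
Consider the inverse roots of all the $L(s,\pi_\chi,r)$, $r\in\cR$, that are congruent to an element of $A$. From the definition we obtain:
\begin{equation}\label{oldgood}
\begin{minipage}{0.8\textwidth}
If $\chi(\theta_Q)\neq0$, then the forced ones are simple in their own $L$-functions, and the others are simple, pairwise distinct, and not in $A$.
\end{minipage}
\end{equation}

\begin{proposition}\label{oldprop}
There are bounded constants $C,D$, independent of $k$, with the following property for $\ell$ large. Let $n$ be an odd multiple of $d$. Choose $v_i\in\mathcal P_i(n)$ uniformly and independently, and put $Q=\{v_1,\dots,v_k\}$. Then the image of $\theta_Q$ in $\FF[\Delta_Q]$ lies in $\fm^{D+1}$ with probability at most $\ell^C(2/\ell)^k$.
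\end{proposition}

\begin{proof}
A class $x\in H^1(U_Q,\hg)$ gives a homomorphism $\FF[\Delta_Q]\to\FF[\epsilon]/(\epsilon^2)$. It sends $\Theta$ to $(1+\epsilon D_x)\Theta_0$, with $D_x\in\mathfrak h$. Consider the condition
\begin{equation}\label{versal}
\text{the $D_x$ span $\mathfrak h$ modulo $(1-\Ad\Theta_0)\mathfrak h$.}
\end{equation}

\emph{Step 1: condition \eqref{versal} suffices.} The polynomial $\varphi$ has bounded degree. It is not identically zero on the component of $\mathcal G$ through $\Theta_0$. Indeed, apart from the roots of $P_0$, a general element of that component has distinct eigenvalues, which avoid any given finite set.

Substitute the Cayley transform $(1+Y)(1-Y)^{-1}\Theta_0$ and clear denominators. We get a non-zero polynomial of bounded degree in $Y\in\mathfrak h$. So $\varphi$ vanishes at $\Theta_0$ to order at most a bounded $D$.

For $\ell>D$, the ring $\FF[\Delta_Q]/\fm^{D+1}$ is a power series ring truncated in degree $D+1$. Lift $\Theta$ to a point $\Theta(x)$ of $\mathcal G$ over that power series ring. By \eqref{versal}, the map $(g,x)\mapsto g\Theta(x)g^{-1}$ is formally smooth at $(1,0)$, so it preserves orders of vanishing. It pulls $\varphi$ back to $\varphi(\Theta(x))$. Hence $\theta_Q\notin\fm^{D+1}$.

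\emph{Step 2: the derivative is a triple product.} The form $\sum_{r\in\cR_0}\tr(z_rz_r')$ is non-degenerate on $\mathfrak h$. So \eqref{versal} fails only if some non-zero $z\in\mathfrak h$ commuting with $\Theta_0$ is orthogonal to every $D_x$. Fix a non-zero $z$ commuting with $\Theta_0$.

Take $S'=S$ and $W=\bigoplus_{r\in\cR_0}V_r\otimes H_r^\vee$. This module is acyclic at $S$ and at admissible places. The Hochschild-Serre sequence identifies each of $H^1(U,W)$ and $H^1(U,W')$ with the $\Fr$-invariants of $\bigoplus_{r\in\cR_0}\End(H_r)$. It identifies $H^2(U_Q,W)$ with the coinvariants. Under these identifications, duality is the trace form up to sign.

Let $a$ correspond to the identity, and let $b$ correspond to $z$. The class $x\cup a$ is the image of $a$ under the connecting map of the deformation of $W$ given by $x$. So it is the obstruction to lifting the identity to a $\Fr$-equivariant section $H_r\to H_{r,\FF[\epsilon]}$. This obstruction is the class of $\pm D_x$. Therefore
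\[
\sum_{r\in\cR_0}\tr(z_rD_{x,r})=\pm\langle x,a,b\rangle .
\]

\emph{Step 3: the pair $(a,b)$ is non-degenerate.} Choose $r\in\cR_0$ with $z_r\neq0$. By Lemma~\ref{indep}, we may restrict to elements of $\Gamma_0$ on which the components of $a$ and $b$ for the other members of $\cR_0$ vanish. Let $(h_i)$ be a basis of $H_r$, and let $(h_i^*)$ be the dual basis of $H_{r^\vee}$. Then
\begin{equation}\label{bilinear}
\Phi(a(\gamma_1),b(\gamma_2))(Y)=\sum_{i,j}z_{ij}\langle Yh_i(\gamma_1),h_j^*(\gamma_2)\rangle ,
\end{equation}
where $(z_{ij})$ is the matrix of $z_r$. Since $\hg$ acts non-trivially on $V_r$, Lemma~\ref{indep} allows us to make this non-zero.

If $r\not\cong r^\vee$, we can at the same time make all $h_i(\gamma_2)$ vanish. This gives \eqref{nondeg}.

Suppose that $r$ carries a form $(\,,\,)$ of sign $\varsigma$. The form on $H_r$ has sign $-\varsigma$. So $z_r$ corresponds to a tensor $\sum y_{ij}h_i\otimes h_j$ with $y_{ji}=\varsigma y_{ij}$. Up to sign, \eqref{bilinear} equals $\sum y_{ij}(Yh_i(\gamma_1),h_j(\gamma_2))$. Since $(Yu,u')=-\varsigma(Yu',u)$, this expression changes sign when $\gamma_1$ and $\gamma_2$ are exchanged. Again \eqref{nondeg} holds.

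We now apply Proposition~\ref{random}, and sum over the at most $\ell^{\dim\mathfrak h}$ choices of $z$.
\end{proof}

\subsection{The new zeros}\label{new} Now let $Q=\{v_1,\dots,v_k\}$ with $v_i\in\mathcal P_i(d)$, and put $V=\bigoplus_{r\in\cR}V_r$. We call $\beta\in\FF$ \emph{new} if $\beta^d=\mu(t_i)$ for some $i$ and some non-zero weight $\mu$ of $V$. By \eqref{ti}, $\beta$ determines $i$ and $\mu$, and $\beta\notin B$. There are at most $k|\Omega|d$ new elements.

Let $H_{\beta,R}$ be the summand of $H^1_c(\overline U_Q,V_R)$ cut out by $\beta$. Let $\theta_\beta\in\ZZ_\ell[\Delta_Q]$ be the discriminant of the characteristic polynomial of $\Fr$ on $H_{\beta,R_Q}$.

\begin{proposition}\label{newprop}
After enlarging $C$ and $D$, the following holds for $\ell$ large. Let $\beta$ be new, and choose the $v_i\in\mathcal P_i(d)$ uniformly and independently. Then the image of $\theta_\beta$ in $\FF[\Delta_Q]$ lies in $\fm^{D+1}$ with probability at most $\ell^C(2/\ell)^{k-1}$.
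\end{proposition}

\begin{proof}
Let $\beta^d=\mu(t_i)$. We fix $v=v_i$ and let the other $k-1$ places vary. Let $V_\mu=\bigoplus_rV_{r,\mu}$ be the weight space, of dimension $m$. Let $W_0$ be the twist of $V$ by the character $\Fr\mapsto\beta^{-1}$, and put $W_0'=W_0^\vee(1)$.

By \eqref{ti} and Lemma~\ref{large}(d), both modules are acyclic at $S$ and at $Q-\{v\}$, and both have no cohomology on $U$. The group $D_v$ acts trivially on $V_\mu\subset W_0$, and the other weight spaces are acyclic at $v$. Thus
\[
H^1(F_v,W_0)={\rm Hom}(D_v,V_\mu),\qquad H^1(F_v,W_0')={\rm Hom}(D_v,V_\mu^\vee).
\]
Fix a Frobenius lift $\phi\in D_v$, and an element $\tau\in I_v$ generating the maximal pro-$\ell$ quotient of $I_v$. By the Gysin sequence, evaluation at $\tau$ gives isomorphisms
\begin{equation}\label{residue}
H^1(U_Q,W_0)\cong V_\mu,\qquad H^1(U_Q,W_0')\cong V_\mu^\vee .
\end{equation}
All these classes come from $U-\{v\}$.

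\emph{Step 1: reduction to a matrix $g$.} Put $R'=\FF[\Delta_{Q-\{v\}}]$. The sheaf $V_{R'}$ is unramified at $v$. By excision, $H_{\beta,R'}$ is the summand of $\partial^0_v(V_{R'})$ cut out by $\beta$. So $H_{\beta,R'}=V_\mu\otimes R'$, and $\Fr$ acts on it by a scalar $\beta'\in R'$ lifting $\beta$.

Choose a quotient $\Delta_v\to\ZZ/\ell$ such that inertia acts non-trivially on the $\mu$-weight space of the corresponding deformation. It gives a quotient $R'[\eta]/(\eta^\ell)$ of $\FF[\Delta_Q]$. Over this ring we can write $\Fr=\beta'(1+\eta\tilde g)$, and so
\[
\theta_\beta=(\beta'\eta)^{m(m-1)}\disc(\tilde g).
\]
Let $g\in\bigoplus_r\End(V_{r,\mu})\otimes R'$ be the reduction of $\tilde g$ modulo $\eta$. The discriminant is a non-zero polynomial of degree $m(m-1)$ on the quotient of $\bigoplus_r\End(V_{r,\mu})$ by the scalars. Suppose that the differential of $g$ at the closed point maps onto this quotient. Then $\theta_\beta\notin\fm^{2m^2+1}$, provided that $\ell>2m^2$. It remains to bound the probability that the differential is not surjective.

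\emph{Step 2: a formula for $g$.} We use only the tangent vectors coming from classes $x\in H^1_{c,\{v\}}(U_Q,\hg)$. Represent $x$ by a cocycle vanishing on $D_v$. It gives deformations $W_{0,\Lambda}$ and $W'_{0,\Lambda}$ over $\Lambda=\FF[\epsilon]/(\epsilon^2)$, which are constant on $D_v$. In particular, $\beta'$ maps to $\beta$. Let $g_\Lambda$ be the image of $g$. The isomorphisms \eqref{residue} hold over $\Lambda$, so we can define an endomorphism $\Sigma=\Sigma_0+\epsilon\Sigma_x$ of $V_\mu^\vee\otimes\Lambda$ by
\[
b(\phi)=\Sigma\,b(\tau)\quad\text{for all } b\in H^1(U_Q,W'_{0,\Lambda}).
\]

Both $H^1_c(U_Q,W_{0,\Lambda})$ and $H^2_c(U_Q,W_{0,\Lambda})$ are identified with $H_{\beta,\Lambda}$. Up to a universal sign, $g_\Lambda$ is the connecting map between them for the deformation over $\Lambda[\eta]/(\eta^2)$. In that deformation, $D_v$ acts on the $\mu$-weight space by a character $1+\eta\kappa$, with $\kappa(\tau)\in\FF^\times$.

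The first group is the image of $H^0(F_v,W_{0,\Lambda})=V_\mu\otimes\Lambda$ under the boundary map. The local connecting map sends $u$ to $\kappa u$, and boundary maps commute with connecting maps up to sign. Pairing with $b$ and using the local cup product at $v$, we get
\[
\langle g_\Lambda u,b\rangle=c\,\bigl(\kappa(\phi)\langle u,b(\tau)\rangle-\kappa(\tau)\langle u,b(\phi)\rangle\bigr)
\]
for a fixed $c\in\FF^\times$. Apply the same computation to the twist by $\Fr\mapsto1+\eta$. For this twist $g_\Lambda=1$, $\kappa(\tau)=0$ and $\kappa(\phi)=d$, so $\langle u,b\rangle=cd\,\langle u,b(\tau)\rangle$. Hence the transpose of $g_\Lambda$ is
\[
{}^tg_\Lambda=d^{-1}\bigl(\kappa(\phi)-\kappa(\tau)\Sigma\bigr).
\]
It therefore suffices that $x\mapsto\Sigma_x$ map onto $\bigoplus_r\End(V_{r,\mu}^\vee)$.

\emph{Step 3: $\Sigma_x$ is a triple product.} Let $a_0\in H^1(U_Q,W_0)$ and $b_0\in H^1(U_Q,W_0')$. Lift $b_0$ to a cocycle $b_0+\epsilon b_1$ over $\Lambda$, with $b_1(\tau)=0$ in $V_\mu^\vee$. Then $b_1(\phi)=\Sigma_xb_0(\tau)$ and $db_1=-x\cup b_0$. So the class $x\cup b_0\in H^2_c(U_Q,W_0')$ is, up to sign, the boundary of $b_1|_{D_v}\in H^1(F_v,W_0')$. Pairing with $a_0$ gives
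\[
\langle x,a_0,b_0\rangle=c'\,\langle a_0(\tau),\Sigma_xb_0(\tau)\rangle
\]
for a fixed $c'\in\FF^\times$.

By \eqref{residue}, a non-zero linear form $z$ on $\bigoplus_r\End(V^\vee_{r,\mu})$ therefore satisfies
\[
z(\Sigma_x)=\sum_{r,j,j'}z^r_{jj'}\,\langle x,a_{r,j},b_{r,j'}\rangle ,
\]
with coefficients $z^r_{jj'}$ not all zero. Here $(a_{r,j})$ and $(b_{r,j'})$ are bases of the $r$-components of the two spaces in \eqref{residue}. This sum is a single triple product $\langle x,a,b\rangle$ for $S'=S\cup\{v\}$. Namely, $W$ has one copy of the $r$-component of $W_0$ for each pair $(r,j)$, and
\[
a=(a_{r,j}),\qquad b=\Bigl(\sum_{j'}z^r_{jj'}b_{r,j'}\Bigr).
\]

Regard the $a_{r,j}$ and the $b_{r,j'}$ as classes in $H^1(\overline\Gamma,V)$. The former have $\Fr$-eigenvalue $\beta$, and the latter have eigenvalue $q/\beta$. These eigenvalues differ, because their $d$-th powers $\mu(t_i)$ and $\mu(t_i)^{-1}$ differ by \eqref{ti}. So all these classes are linearly independent. By Lemma~\ref{indep}, there are $\gamma_1,\gamma_2\in\Gamma_0$ with $a(\gamma_2)=0$ and $\Phi(a(\gamma_1),b(\gamma_2))\neq0$. Thus $(a,b)$ is non-degenerate.

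We apply Proposition~\ref{random} with $I=\{1,\dots,k\}-\{i\}$, and sum over the at most $\ell^{m^2}$ choices of $z$.
\end{proof}

\section{Simple zeros and non-vanishing}\label{sec:main}

\begin{theorem}\label{main}
Let $\G$ be a split semisimple group over a global function field $F$, and let $\pi$ be a cuspidal representation of $\G(\mathbb A_F)$ with full monodromy. Let $\cR$ be a finite set of non-trivial irreducible representations of $\hG$, and let $\mathcal Z$ be a finite set of complex numbers.

Then there are infinitely many cuspidal representations $\pi'$ with full monodromy, no two of them nearly equivalent, which satisfy the following for all $r\in\cR$.
\begin{itemize}
\item[(i)] {\rm (Simplicity).} Every zero of $L(s,\pi',r)$ is simple.
\item[(ii)] {\rm (Disjointness).} If $r'\in\cR$ and $r'\not\cong r$, then every common zero of $L(s,\pi',r)$ and $L(s,\pi',r')$ is a forced zero of both.
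\item[(iii)] {\rm (Non-vanishing).} If $s_0\in\mathcal Z$, then $L(s_0,\pi',r)\neq0$ unless $s_0$ is a forced zero.
\end{itemize}
For $r\in\cR$, the forced zeros of $L(s,\pi',r)$ are those of $L(s,\pi,r)$. If $\pi$ is globally generic, the $\pi'$ can be taken globally generic.
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain} Enlarge $\cR$ so that it is stable under duality. By \S~\ref{weil}, we need only consider those $s_0\in\mathcal Z$ for which $q^{s_0}$ is algebraic of absolute value $\sqrt q$. We include these numbers in $A$.

Let $C$ and $D$ be the constants of \S~\ref{sec:var}, taken to be integers. Put $k=C+3$. Take $M>4k|\Omega|D$, large enough for Lemma~\ref{kummer} and for \eqref{ti}. Take $\ell$ large, as in Lemma~\ref{kummer}.

Choose the $v_i\in\mathcal P_i(d)$ at random. By Propositions~\ref{oldprop} and \ref{newprop}, the probability that $\theta_Q$ or some $\theta_\beta$ has image in $\fm^{D+1}$ is at most
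\[
(1+k|\Omega|\ell)\,\ell^C(2/\ell)^{k-1}=O(1/\ell).
\]
So we can fix a set $Q$ for which none of them does. By Lemma~\ref{count}, the proportion of characters of $\Delta_Q$ that kill one of these elements is at most
\[
(1+k|\Omega|d)\,D/\ell\le D/\ell+k|\Omega|D/M<1/2 .
\]
Let $\chi\neq1$ be a character that kills none of them, and put $\pi'=\pi_\chi$.

We claim that every inverse root of $L(s,\pi',r)$ reduces to an element of $A$ or to a new element. The polynomial $L^{S\cup Q}(s,\pi',r)$ is congruent to
\[
L^S(s,\pi,r)\prod_{i=1}^k\prod_\mu\bigl(1-\mu(t_i)q^{-ds}\bigr),
\]
where $\mu$ runs through the weights of $r$ with multiplicity. The group $D_{v_i}$ acts trivially on the zero weight space of $r\circ\sigma_\chi$. By \eqref{euler}, the reduction of $L(s,\pi',r)$ therefore divides the same product with the factors $\mu=0$ removed.

So an inverse root $\alpha'$ violating the claim reduces to an inverse root $b$ of $L^S(s,\pi,r)$ with $|b|\le1$. Now $q/\alpha'$ is an inverse root of $L(s,\pi',r^\vee)$. Thus $q/b$ is congruent to a new element, or to an inverse root of $L^S(s,\pi,r^\vee)$. The first case is impossible, since $q/b\in B$. The second is impossible by Lemma~\ref{large}(b), since $|q/b|>\sqrt q$. This proves the claim.

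The inverse roots that reduce into $A$ satisfy (i)--(iii) by \eqref{oldgood}. Those that reduce to a new element $\beta$ are eigenvalues of $\Fr$ on the specialization of $H_{\beta,R_Q}$ at $\chi$. They are simple and pairwise distinct, for all $r\in\cR$ together, because $\chi(\theta_\beta)\neq0$. They do not lie in $A$, because $\beta\notin B$. Hence $\pi'$ satisfies (i)--(iii).

The remaining properties of $\pi'$ come from Theorem~\ref{twists} and \S~\ref{old}. The parameter of $\pi'$ is ramified at a place of degree $(\ell-1)/M$. Letting $\ell$ grow, we obtain infinitely many near equivalence classes. \qed

\begin{corollary}\label{cor}
Let $\G$ be any split semisimple group over any global function field, and let $\cR$ be a finite set of non-trivial irreducible representations of $\hG$. There are infinitely many globally generic cuspidal representations $\pi$ with full monodromy such that, for every $r\in\cR$,
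\[
L(1/2,\pi,r)\neq0
\]
and all zeros of $L(s,\pi,r)$ are simple. In particular, Frobenius acts semisimply on $H^1(\overline X,j_*(r\circ\sigma))$, where $\sigma$ is the parameter of $\pi$ at any $\lambda$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main}, with $\mathcal Z=\{1/2\}$, to the representation of Proposition~\ref{exist}.
\end{proof}

\subsection{Minimal vanishing with density one} Keep $\pi$, $\cR$ and $\mathcal Z$ as in Theorem~\ref{main}, and fix one place $\lambda$ as in \S~\ref{proofmain}. Let $Q_n$ be the set of all admissible places of degree at most $n$. Let $\mathcal F_n$ be the set of near equivalence classes of cuspidal representations that are unramified outside $S\cup Q_n$ and whose parameter reduces to $\bar\sigma$. By \S~\ref{sec:twist}, $\mathcal F_n$ is indexed by the characters of $\Delta_{Q_n}$.

\begin{theorem}\label{density}
For all $\pi'\in\mathcal F_n$ outside a subset of proportion $O(1/n)$, and for all $r\in\cR$ and $s_0\in\mathcal Z$, we have
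\[
\mathop{\rm ord}_{s=s_0}L(s,\pi',r)=
\begin{cases}1&\text{if $s_0$ is a forced zero of $L(s,\pi,r)$,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{proof}
Let $n\ge d$, and choose $j$ with $d\ell^j\le n<d\ell^{j+1}$. By Proposition~\ref{oldprop}, there is a set $Q'\subset Q_n$ of $k$ places of degree $d\ell^j$ such that the image of $\theta_{Q'}$ is not in $\fm^{D+1}$. For these places, $\ell^{j+1}$ divides $q_v-1$. The element $\theta_{Q_n}$ maps to $\theta_{Q'}$. By Lemma~\ref{count}, $\chi(\theta_{Q_n})=0$ for a proportion at most $D/\ell^{j+1}\le Dd/n$ of the characters $\chi$. For all other $\chi$, the assertion follows from \eqref{oldgood}.
\end{proof}

\end{document}
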